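\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\bt}{\mathbf t}

\title{Manin's iterated integrals of modular forms with a fixed denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F72, 37A17, 60F05}

\begin{document}
\begin{abstract}
We show that Manin's iterated integrals of any length, taken from $i\infty$ to the fractions with a single denominator $c$, are asymptotically distributed as iterated It\^o integrals of complex Brownian motion. For smooth test functions the error is $O(1/\log c)$, which is best possible. We also show that every moment is a polynomial in $\log c$ up to an error $O(c^{-\delta/\log\log c})$.
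\end{abstract}
\maketitle

\section{Introduction}

Chen's iterated integrals \cite{Chen} detect the nilpotent quotients of a fundamental group in the way that periods detect homology. Manin \cite{Manin} formed them from cusp forms and obtained a noncommutative extension of the classical modular symbols. Up to a power of $2\pi i$, these numbers are central values of additively twisted multiple $L$-functions \cite[Sec.~7]{MR}.

Fix a finite family $(f_i)$ of holomorphic cusp forms of weight 2 for $\Gamma_0(q)$. For a word $v=i_1\cdots i_l$ of length $l(v)=l$ put
\[
I_{z_0}^{z}(v)=\int_{z_0}^{z}f_{i_1}(z_1)\int_{z_0}^{z_1}f_{i_2}(z_2)\cdots\int_{z_0}^{z_{l-1}}f_{i_l}(z_l)\,dz_l\cdots dz_1 .
\]
We are concerned with the random variables
\[
Z_c(v)=(2\log c)^{-l(v)/2}\,I_{i\infty}^{a/c}(v),\qquad a \text{ uniform in }(\Z/c\Z)^\times .
\]

In length 1, Mazur and Rubin \cite{MaRu} conjectured a normal limit law. Petridis and Risager \cite{PR} proved it on average over $c$, and Blomer et al.\ \cite{BFKMMS} found the second moment for prime $c$. Kim and Lee \cite{KL} have recently proved the normal law for every individual denominator, without a rate, and determined the variance up to $o(\log c)$.

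Higher lengths were studied by Matthes and Risager \cite{MR}, on average over the multiples $c\le M$ of $q$. They obtained a limit law in length 2 and the leading term of the moments in every length. They also observed that from length 3 on these moments need not determine a distribution, which left convergence open.

We treat all lengths without averaging over $c$, and with the optimal error term. Let
\[
\sigma_{ij}=\frac{4}{\operatorname{vol}(\Gamma_0(q)\backslash\mathbb H)}\int_{\Gamma_0(q)\backslash\mathbb H}f_i(z)\overline{f_j(z)}\,dx\,dy .
\]
Let $(\mathsf B_i)$ be a complex Brownian motion with $\E\,\mathsf B_i(t)\overline{\mathsf B_j(t)}=\sigma_{ij}t$ and $\E\,\mathsf B_i(t)\mathsf B_j(t)=0$, and put
\[
W_t(i_1\cdots i_l)=\int_{t>t_1>\dots>t_l>0}d\mathsf B_{i_1}(t_1)\cdots d\mathsf B_{i_l}(t_l).
\]

\begin{thm}\label{thm:law}
Let $v_1,\dots,v_k$ be words of arbitrary lengths. As $c\to\infty$ through all integers, $(Z_c(v_j))_j$ converges in distribution to $(W_1(v_j))_j$. If $\Phi$ is a smooth function on $\C^k$ each of whose partial derivatives grows at most polynomially, then
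\[
\E\,\Phi\big(Z_c(v_1),\dots,Z_c(v_k)\big)=\E\,\Phi\big(W_1(v_1),\dots,W_1(v_k)\big)+O\Big(\frac1{\log c}\Big).
\]
\end{thm}

For the moments we obtain all lower order terms.

\begin{thm}\label{thm:moments}
For any words $v,w$ there is a $\delta>0$ such that, as $c\to\infty$,
\[
\frac1{\varphi(c)}\sum_{a\in(\Z/c\Z)^\times}I_{i\infty}^{a/c}(v)\overline{I_{i\infty}^{a/c}(w)}=P_{v,w}(\log c)+O\big(c^{-\delta/\log\log c}\big).
\]
Here $P_{v,w}$ is a polynomial of degree at most $\min(l(v),l(w))$ which depends on $c$ only through $\gcd(c,q)$. If $v=i_1\cdots i_l$ and $w=j_1\cdots j_l$, its coefficient of degree $l$ is $2^l\sigma_{i_1j_1}\cdots\sigma_{i_lj_l}/l!$.
\end{thm}

By the shuffle relations, every mixed moment of iterated integrals is a linear combination of these sums.

\begin{rem}
Averaging Theorem \ref{thm:law} over $c$ shows that the variables of \cite{MR} converge in every length, and identifies the limit. To our knowledge the rate in Theorem \ref{thm:law}, and Theorem \ref{thm:moments} beyond the second moment, are new also for classical modular symbols. In the case of the second moment, Theorem \ref{thm:moments} gives the constant term in the variance predicted in \cite{MaRu}, a question left aside in \cite{KL}.
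\end{rem}

\begin{rem}
The error in Theorem \ref{thm:law} cannot be replaced by $o(1/\log c)$ in any length $l\ge1$. Take nonzero forms $f_i$. The forms $2f_i(2z)$ of level $2q$ have the same $\sigma_{ij}$, and their iterated integrals with denominator $2c$ are distributed as those of the $f_i$ with denominator $c$. An error $o(1/\log c)$ for $\Phi(z)=|z|^2$ and both families would give $(\log 2c/\log c)^l=1+o(1/\log c)$, which is false. In Theorem \ref{thm:moments}, on the other hand, we expect a power saving, and our method falls short of it.
\end{rem}

\begin{rem}
We cut the geodesic from $i\infty$ to $a/c$ at $a/c+i/c$. The first half depends on $a/c$ and the second on $\bar a/c$. Kim and Lee \cite{KL}, and independently El-Baz, Str\"ombergsson and Wu \cite{ESW}, extended work of Shkredov \cite{Sh} to show that the halves become independent when a middle segment of length $\epsilon\log c$ is deleted. For our error terms this segment has to be kept. The main new result is Theorem \ref{thm:triple}: the two ends and the midpoint are \emph{jointly} independent.

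We deduce it from pairwise independence, using the symmetry $a\mapsto ra$ and bounds for Hecke operators. This symmetry was used for equidistribution in \cite{ELS}. Qualitative passages from pairwise to joint independence are known from the theory of joinings \cite{dJR,EL}, and our count over Hecke neighbours was suggested by an argument of Host \cite{Host}.
\end{rem}

\begin{rem}
Like \cite{KL} and \cite{ESW}, we rely on the flattening theorem in Zhang's preprint \cite{Zh}, quoted as Theorem \ref{thm:zhang}. We apply it only to divisors of $c$, so for squarefree $c$ the case proved by Bourgain, Gamburd and Sarnak \cite{BGS} suffices.
\end{rem}

\begin{rem}
Section \ref{sec:prelim} fixes notation and recalls standard estimates. Section \ref{sec:horo} treats one half of the geodesic by means of the Laplacian, and Section \ref{sec:indep} contains the independence results. Theorems \ref{thm:moments} and \ref{thm:law} are proved in Sections \ref{sec:moments} and \ref{sec:law}.
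\end{rem}

\section{Noncommutative modular symbols and the geodesic flow}\label{sec:prelim}

Throughout, $q\ge 3$, $c$ is large and $T=\log c$. Implied constants may depend on $q$, the forms, the words and the test functions. The letter $\delta$ denotes a small positive constant which may change from line to line.

\subsection{Generating series}
Fix $l$ at least as large as the length of every word considered. We work with polynomials in noncommuting variables $X_i$, modulo monomials of degree greater than $l$. Let $\mathcal G$ be the group of such polynomials with constant term 1, and $|J|\ge1$ the Euclidean norm of $J\in\mathcal G$. Let $[\lambda]$ be the automorphism $X_i\mapsto\lambda X_i$. The series $J_{z_0}^z=\sum_vI_{z_0}^z(v)X_v\in\mathcal G$ is holomorphic in $z$ and satisfies (see \cite[Prop.~2.1]{MR})
\[
\partial_zJ_{z_0}^z=\sum_if_i(z)X_iJ_{z_0}^z,\qquad J_{z_1}^{z_2}J_{z_0}^{z_1}=J_{z_0}^{z_2}.
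\]
Put $F_t(x)=J_{i\infty}^{x+ie^{-t}}$. Since $yf_i(z)$ is bounded and decays at the cusps,
\begin{equation}\label{eq:trivial}
|F_t(x)|\ll T^l,\qquad|\partial_xF_t(x)|\ll e^tT^l\qquad(t\le T).
\end{equation}

For $\psi$ on $\mathcal G$, let $D_i\psi(J)$ and $D_{\bar i}\psi(J)$ be the derivatives $\partial_\epsilon$ and $\partial_{\bar\epsilon}$ of $\psi((1+\epsilon X_i)J)$ at $\epsilon=0$. The operators $D_i$ and $D_{\bar j}$ commute. The indices $\alpha,\beta$ will run through all $i$ and all $\bar i$.

The series $W_t=\sum_vW_t(v)X_v$ solves $dW_t=\sum_iX_iW_t\,d\mathsf B_i$ and has moments of all orders. By It\^o's formula, $e^{t\LL}\psi(J):=\E\,\psi(W_tJ)$ is the semigroup generated by
\[
\LL=\sum_{i,j}\sigma_{ij}D_iD_{\bar j}.
\]
As $d\mathsf B_i\,d\mathsf B_j=0$, the It\^o and Stratonovich equations for $W$ agree. Hence $W_t$ is a limit of ordered products of exponentials of independent symmetric increments, and $W_t^{-1}$ has the law of $W_t$. If $W'$ is an independent copy of $W$, Brownian scaling now gives
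\begin{equation}\label{eq:glue}
[2^{-1/2}]\big((W_1')^{-1}W_1\big)\overset{\text{law}}=W_1 .
\end{equation}

We say that a function on $\mathcal G$ has \emph{order $j$} if it equals $T^{-j/2}\psi_0([T^{-1/2}]J)$, where $\psi_0$ is smooth and $\psi_0$ and its derivatives are $O(|J|^{O(1)})$ uniformly in $T$. No test function will be differentiated more than ten times, so only the bounds for these derivatives enter. Each $D_\alpha$ raises the order by one, and $e^{t\LL}$ preserves it for $0\le t\le T$.

\subsection{The geodesic flow}
Let $G=\mathrm{PSL}_2(\R)$, $\Gamma=\Gamma(q)$ and $\X=\Gamma\backslash G$. Quotients of $G$ carry the invariant probability measure. Write
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad g_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\qquad S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
We lift $f_k$ to the function $\phi_k(h)=-if_k(hi)j(h,i)^{-2}$ on $\X$, where $j$ is the automorphy factor, and put $\phi_{\bar k}=\overline{\phi_k}$. Then $\phi_\alpha(hS)=-\phi_\alpha(h)$ and
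\begin{equation}\label{eq:ode}
\partial_t\,\psi(F_t(x))=\sum_\alpha\phi_\alpha(n(x)g_t)\,D_\alpha\psi(F_t(x)).
\end{equation}

Write $f_k\,dz=\tilde f_k(\zeta)\,d\zeta$ in a disc coordinate centred at $hi$. If the tangent vector $h$ points in the direction $\theta$, then
\[
\phi_k(hg_t)=\tfrac12\cosh^{-2}(t/2)\,e^{i\theta}\tilde f_k\big(e^{i\theta}\tanh(t/2)\big).
\]
Averaging over $\theta$ gives, for unbarred indices and $k\ge1$,
\begin{gather}
\int_\X\phi_{i_1}(hg_{t_1})\cdots\phi_{i_k}(hg_{t_k})\,dh=0,\label{eq:hol}\\
\int_\X\phi_i(hg_t)\phi_{\bar j}(h)\,dh=\frac{\sigma_{ij}}{4\cosh^2(t/2)}.\label{eq:corr}
\end{gather}

\subsection{The two halves}
Put $C=qc$. Fix a unit $a_0$ modulo $q$, and let $\E_\Omega$ be the average over
\[
\Omega=\{a\in(\Z/C\Z)^\times: a\equiv a_0\bmod q\}.
\]
The average over $(\Z/c\Z)^\times$ is recovered by averaging over $a_0$. The density $\varpi=C|\Omega|^{-1}1_\Omega$ is $O(\log T)$. Let $a^*=-\bar a$, where $\bar a$ is the inverse modulo $C$, and let
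\[
m_a=n(a/c)g_T
\]
be the midpoint of the geodesic. If $ad\equiv1\bmod C$, then
\begin{equation}\label{eq:flip}
\gamma\, m_{-d}=m_aS,\qquad\text{where }\gamma=\begin{pmatrix}a&(ad-1)/c\\c&d\end{pmatrix}.
\end{equation}
The class of $\gamma$ modulo $q$ is the same for all $a\in\Omega$. So the $f_i'=f_i|_2\gamma$ are cusp forms for $\Gamma$ which do not depend on $a$, and they have the same $\sigma_{ij}$. Define $F_t'$ and $\phi'_\alpha$ from them. Then
\begin{gather}
J_{i\infty}^{a/c}=F_T'(a^*/c)^{-1}F_T(a/c),\label{eq:split}\\
\xi_\alpha(t):=\phi_\alpha(n(a/c)g_t)=\phi_\alpha(m_ag_{t-T})=-\phi'_\alpha(n(a^*/c)g_{2T-t}).\label{eq:xi}
\end{gather}

\subsection{Mixing and Hecke operators}
Fix a left-invariant Riemannian metric on $G$, and let $\|H\|$ be the sum of the supremum and the Lipschitz constant of $H$. We have $\|\phi_\alpha\|<\infty$. Right translation by $g$ multiplies $\|H\|$ by $O(|g|^2)$, where $|g|$ is the matrix norm. For $(R,q)=1$ put $\Gamma_R=\Gamma\cap\Gamma_0(R)$ and $\X_R=\Gamma_R\backslash G$. Selberg's spectral gap \cite{Sel} gives, uniformly in $R$,
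\begin{equation}\label{eq:mix}
\int_{\X_R}H(hg)\overline{H(h)}\,dh\ll|g|^{-\delta}\|H\|^2\qquad\text{if }\textstyle\int H=0 .
\end{equation}

Let $\hgt(z)=\max_{\gamma\in\SL(\Z)}\Im\gamma z$. Summing over the bottom rows of $\gamma$ shows that
\begin{equation}\label{eq:cusp}
\operatorname{meas}\{x\in[0,1]:\hgt(x+iy)>Y\}\le2/Y\qquad(y\le1\le Y).
\end{equation}
The thickening argument of \cite[Prop.~2.4.8]{KM} turns uniform mixing into
\[
\int_0^1H(hn(x)g_\tau)\,dx=\int_{\X_R}H+O\big((R\hgt(hi))^{O(1)}e^{-\delta\tau}\|H\|\big)\qquad(\tau\ge0),
\]
where the polynomial factor accounts for the volume and the injectivity radius. Let $0\le s\le t$, and let $A$ be $q$-periodic with $|A|\le1$ and Lipschitz constant at most $e^s$. Take $h=n(x)g_{(s+t)/2}$ and $\tau=(t-s)/2$, integrate against $A(x)$, and discard large heights by \eqref{eq:cusp}. This gives
\begin{equation}\label{eq:horo}
\frac1q\int_0^qA(x)H(n(x)g_t)\,dx=\frac1q\int_0^qA\cdot\int_{\X_R}H+O\big(R^{O(1)}e^{-\delta(t-s)}\|H\|\big).
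\end{equation}

Finally we need the bound of Gelbart and Jacquet \cite{GJ} for Hecke operators; see also \cite{COU}. Let $g\in G$ be proportional to a primitive integer matrix of determinant $k$, and let $(k,N)=1$. Then for $H_1,H_2\in L^2(\Gamma(N)\backslash G)$,
\begin{equation}\label{eq:hecke}
\Big|\int H_1(gh)\overline{H_2(h)}\,dh-\int H_1\int\overline{H_2}\Big|\le d(k)k^{-1/4}\|H_1\|_2\|H_2\|_2 .
\end{equation}
Here $d(k)$ is the divisor function, and the first integral is taken on a finite cover.

\section{Averages over closed horocycles}\label{sec:horo}

This section applies to any cusp forms for $\Gamma$, so to $F'$ as well as to $F$. Put $\mu_t(\psi)=\frac1q\int_0^q\psi(F_t(x))\,dx$ and $\Delta=4y^2\partial_z\partial_{\bar z}$. If $M(t)$ is the mean of a $q$-periodic function $U$ on the line $y=e^{-t}$, then the mean of $\Delta U$ on that line is $M''(t)+M'(t)$.

\begin{lem}\label{lem:Lp}
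Let $\psi$ have order $j$, let $t\le T$, and fix $p<\infty$. Then $\psi(F_t(x))$ has norm $O(T^{-j/2})$ in $L^p([0,q])$, and $\psi(F_t(a/c))$ has norm $O(T^{-j/2}\log T)$ in $L^p(\Omega)$.
\end{lem}

\begin{proof}
Let $p$ be a positive integer, and let $M_v(t)$ be the mean of $|I_{i\infty}^z(v)|^{2p}$ on $y=e^{-t}$. For $v=iv'$ we have
\[
\Delta|I(v)|^{2p}=4p^2y^2|f_i|^2|I(v')|^2|I(v)|^{2p-2}\ge0 .
\]
So $(e^tM_v')'\ge0$ and $M_v$ is increasing. By H\"older's inequality,
\[
M_v(T)\le\int_{-\infty}^T(M_v''+M_v')\,dt\ll T\,M_{v'}(T)^{1/p}M_v(T)^{1-1/p}.
\]
By induction $M_v(t)\ll T^{p\,l(v)}$, so $|[T^{-1/2}]F_t|$ has bounded moments. This is the first claim. For $|x-a/c|\le1/c$ the element $F_t(a/c)F_t(x)^{-1}$ is bounded. Together with $\varpi\ll\log T$ this gives the second.
\end{proof}

\begin{prop}\label{prop:half}
If $\psi$ has order $0$ and $0\le t\le T$, then $\mu_t(\psi)=\E\,\psi(W_t)+O(1/T)$.
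\end{prop}

The comparison of geodesics with Brownian paths is classical \cite{GLJ}, and qualitative limit theorems for iterated integrals along hyperbolic flows are in \cite{KeMe}. To get the rate we use correctors, as in homogenization theory.

\begin{proof}
If $\theta$ is smooth, bounded and of mean zero on $\Gamma\backslash\mathbb H$, the spectral gap gives $e^{s\Delta}\theta(z)\ll\min(1,\hgt(z)e^{-\delta s})$. Thus $\chi=-\int_0^\infty e^{s\Delta}\theta\,ds$ solves $\Delta\chi=\theta$ and is $O(\log(2\hgt z))$. By interior estimates its hyperbolic gradient obeys the same bound. In this way we solve
\[
\Delta\chi_{ij}=4y^2f_i\overline{f_j}-\sigma_{ij},\quad
\Delta\chi_{kij}=4y^2f_k\,\partial_{\bar z}\chi_{ij},\quad
\Delta\chi_{\bar kij}=4y^2\overline{f_k}\,\partial_z\chi_{ij}.
\]
The last two right-hand sides are bounded because $f_k$ is cuspidal. They have mean zero by Stokes' theorem, applied to $\chi_{ij}f_k\,dz$ and $\chi_{ij}\overline{f_k}\,d\bar z$.

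For $u$ of order 0 and $J=J_{i\infty}^z$ put
\[
U(z)=u(J)-\sum_{i,j}\chi_{ij}(z)D_iD_{\bar j}u(J)+\sum_{\alpha,i,j}\chi_{\alpha ij}(z)D_\alpha D_iD_{\bar j}u(J).
\]
Since $J$ is holomorphic,
\begin{equation}\label{eq:lap}
\Delta(u(J))=4y^2\sum_{i,j}f_i\overline{f_j}\,D_iD_{\bar j}u(J).
\end{equation}
By the product rule, the terms of $\Delta U$ with two operators $D$ add up to $\LL u(J)$, and those with three cancel. The others have four or five, with coefficients $O(\log(2\hgt z))$.

Let $M(s)$ be the mean of $U$ on $y=e^{-s}$, and put $\tilde\mu_s(u)=M(s)+M'(s)$. By \eqref{eq:cusp} and Lemma \ref{lem:Lp},
\begin{equation}\label{eq:mu1}
\partial_s\tilde\mu_s(u)=\mu_s(\LL u)+O(T^{-2})\qquad(0\le s\le T).
\end{equation}
From \eqref{eq:lap} we get $(\partial_s^2+\partial_s)\mu_s(u)\ll\min(1,e^s)/T$ for all $s\le T$. Multiplying by $e^s$ and integrating from $-\infty$ gives the same bound for $\partial_s\mu_s(u)$. All other terms of $\tilde\mu_s(u)-\mu_s(u)$ contain at least two operators $D$. Therefore
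\begin{equation}\label{eq:mu2}
\tilde\mu_s(u)=\mu_s(u)+O(1/T)\quad(0\le s\le T),\qquad\mu_0(u)=u(1)+O(1/T).
\end{equation}
Now take $u_s=e^{(t-s)\LL}\psi$. By \eqref{eq:mu1}, and \eqref{eq:mu2} applied to $T\LL u_s$,
\[
\frac d{ds}\tilde\mu_s(u_s)=\mu_s(\LL u_s)-\tilde\mu_s(\LL u_s)+O(T^{-2})\ll T^{-2}.
\]
Integrating over $[0,t]$ and using \eqref{eq:mu2} at both ends gives $\mu_t(\psi)=u_0(1)+O(1/T)$, as claimed.
\end{proof}

\section{Independence of the ends and the midpoint}\label{sec:indep}

We call $A:\Z/C\Z\to\C$ \emph{$L$-smooth} if $|A|\le1$ and $|A(a+1)-A(a)|\le e^{-L}$ for all $a$. Its mean over $\Z/C\Z$ is written $\langle A\rangle$. An integer $r\ge1$ is \emph{admissible} if $r\equiv1\bmod q$ and $(r,c)=1$. In that case $a\mapsto ra$ permutes $\Omega$. For $h\in G$ put $h^{(r)}=g_{-\log r}\,h\,g_{\log r}$. This multiplies the upper right entry by $r$ and divides the lower left entry by $r$, so $m_{ra}=m_a^{(r)}$.

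\subsection{Expansion}
\begin{thm}[Zhang {\cite[Thm.~2.4]{Zh}}]\label{thm:zhang}
Given $\epsilon,\kappa>0$ there are $\omega,\eta>0$ with the following property. Let $d$ be large and let $\rho$ be a probability measure on $\SL(\Z/d\Z)$ with $\|\rho\|_{\ell^2}>d^{-3/2+\epsilon}$. Suppose that
\begin{equation}\label{eq:nonconc}
\rho\{x:\operatorname{Tr}(Mx)\equiv t\bmod d_1\}<d_1^{-\kappa}
\end{equation}
for all $d_1\mid d$ with $d_1>d^\omega$, all $t$, and all matrices $M$ that are nonzero modulo each prime dividing $d$. Then $\|\rho*\rho\|_{\ell^2}<d^{-\eta}\|\rho\|_{\ell^2}$.
\end{thm}

Decompose $\ell^2(\mathbb P^1(\Z/C\Z))=\bigoplus_{d\mid C}V_d$. Here $V_d$ consists of the functions that factor through $\mathbb P^1(\Z/d\Z)$ and are orthogonal to those coming from proper divisors of $d$. It has dimension at least $d/2$. Since $\mathrm{GL}_2$ has $j+1$ orbits on pairs of points of $\mathbb P^1(\Z/p^j\Z)$, the space $V_d$ is irreducible under $\mathrm{GL}_2(\Z/d\Z)$. The scalars and $\SL(\Z/d\Z)$ generate a subgroup of index $d^{o(1)}$. So every $\SL$-constituent of $V_d$ has dimension $\gg d^{1/2}$.

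The next lemma follows the method of Bourgain and Gamburd \cite{BG}; compare \cite[Sec.~3]{Zh}. We need it for $N$ much smaller than any power of $c$.

\begin{lem}\label{lem:expand}
There are $\delta,K>0$ with the following property. Let $N$ be large, $2\le Q\le N$, $u_+=\left(\begin{smallmatrix}1&Q\\0&1\end{smallmatrix}\right)$ and $u_-=\left(\begin{smallmatrix}1&0\\Q&1\end{smallmatrix}\right)$. Let $\nu_0$ be the law of $u_-^{j'}u_+^{j}$, with $j,j'$ independent and uniform in $\{1,\dots,N\}$. If $d\mid C$ and $d\ge N^K$, then $\nu_0$ acts on $V_d$ with norm at most $N^{-\delta}$.
\end{lem}

\begin{proof}
The matrices $u_\pm$ generate a free group $\Lambda$. Let $E$ be the set of reduced words beginning with a nonzero power of $u_+$. The sets $u_-^jE$ are pairwise disjoint, and so are the sets $u_+^j(\Lambda\setminus E)$. Inserting $1=1_E+1_{\Lambda\setminus E}$ between the two averages shows that $\nu_0$ has norm at most $2N^{-1/2}$ on $\ell^2(\Lambda)$. Let $\nu=\check\nu_0*\nu_0$, where $\check\nu_0(x)=\nu_0(x^{-1})$. For an amenable subgroup $\Lambda'$, the representation $\ell^2(\Lambda/\Lambda')$ is weakly contained in $\ell^2(\Lambda)$. Hence $\nu^{*k}(\Lambda')\le(4/N)^k$.

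For $j\le3$ let $p_j(k)$ be the supremum of $\nu^{*k}(V)$ over affine subspaces $V\subset\mathrm{Mat}_2(\R)$ of dimension at most $j$, with $p_{-1}=0$. If $V$ meets $\SL(\R)$, its stabilizer under left multiplication is a proper algebraic subgroup of $\SL(\R)$, hence virtually solvable. By Cauchy--Schwarz, $\nu^{*2k}(V)^2$ is at most the mean of $\nu^{*k}(x^{-1}V\cap x'^{-1}V)$ over independent $x,x'$ with law $\nu^{*k}$. The dimension drops unless $x'x^{-1}$ stabilizes $V$. Thus
\[
p_j(2k)^2\le p_{j-1}(k)+(4/N)^{2k},
\]
and so $p_3(16k)\le2(4/N)^{k/8}\le N^{-k/10}$.

Let $d_1\ge N^{800}$ and $k=\lfloor\log d_1/(800\log N)\rfloor$. The support of $\nu^{*16k}$ consists of matrices of norm $O(N^{192k})$. Consider those that satisfy the congruence in \eqref{eq:nonconc}. Their differences lie in a sublattice of $\Z^4$ of index $d_1$. The determinant of any four differences is then divisible by $d_1$ and smaller than $d_1$ in absolute value, so it vanishes. These matrices therefore lie in an affine hyperplane, and $\nu^{*16k}$ satisfies \eqref{eq:nonconc} with $\kappa=1/16000$. Further convolution preserves this, because the family of congruences is invariant under translation.

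Take this $\kappa$ and $\epsilon=1/10$ in Theorem \ref{thm:zhang}. Put $d'=\gcd(d,c)\ge d/q$, and choose $K$ so large that $d'^{\,\omega}\ge N^{800}$. Starting from the convolution power $\lceil\log d/\log N\rceil$, apply the theorem modulo $d'$ a bounded number of times. We find $k_1\ll\log d/\log N$ such that $\|\nu^{*k_1}\|_{\ell^2}\ll d^{-7/5}$ modulo $d'$, and a fortiori modulo $d$. For a constituent $\pi$ of $V_d$, Plancherel's formula gives $\dim\pi\cdot\|\pi(\nu_0)\|^{4k_1}\ll d^{1/5}$. As $\dim\pi\gg d^{1/2}$, the lemma follows.
\end{proof}

\subsection{Pairwise independence}
For $L\asymp T$, estimates of the type \eqref{eq:AB} below are proved in \cite{KL,ESW}.

\begin{prop}\label{prop:pair}
There is a $\delta>0$ with the following property. Let $\log T\le L\le T$, let $R\le e^{\delta L}$ be admissible, let $A,B$ be $L$-smooth, and let $H$ be a function on $\X_R$ with $\|H\|\le e^{\delta L}$. Then
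\begin{align}
\E_\Omega\,A(a)B((Ra)^*)&=\langle A\rangle\langle B\rangle+O(e^{-\delta L}),\label{eq:AB}\\
\E_\Omega\,A(a)H(m_a)&=\langle A\rangle\textstyle\int H+O(e^{-\delta L}),\label{eq:AH}\\
\E_\Omega\,H(m_a)B((Ra)^*)&=\langle B\rangle\textstyle\int H+O(e^{-\delta L}).\label{eq:HB}
\end{align}
\end{prop}

\begin{proof}
Let $N=\lfloor e^{\epsilon L}\rfloor$ with $\epsilon>0$ small. The final $\delta$ is chosen small in terms of $\epsilon$.

For \eqref{eq:AB} we may assume that $\langle A\rangle=0$ or $\langle B\rangle=0$. Define functions on $\mathbb P^1(\Z/C\Z)$ by
\[
\mathbf A([a:1])=A(a)1_{a\equiv a_0\,(q)},\qquad\mathbf B([1:b])=B(-\bar Rb)1_{b\equiv\bar a_0\,(q)},
\]
and by zero elsewhere. The left side of \eqref{eq:AB} is $|\Omega|^{-1}\sum\mathbf A\mathbf B$. Take $Q=qR$. For $|j|\le N$, the matrix $u_+^j$ changes $\mathbf A$, and $u_-^j$ changes $\mathbf B$, by $O(N^2e^{-L})$ on its support. So we may replace $\mathbf A$ by its image under $\nu_0$.

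The spaces $V_d$ with $d>e^{L/4}$ then contribute $O(N^{-\delta}\log T)$ by Lemma \ref{lem:expand}. If $\langle A\rangle=0$, the mean of $\mathbf A$ over a class modulo $d$ is $O(de^{-L})$. The projection of $\mathbf A$ to the remaining spaces therefore has norm $O(e^{-L/2}\sqrt C)$. The same applies to $\mathbf B$ if $\langle B\rangle=0$. This proves \eqref{eq:AB}.

Next we claim that, for $\Theta$ of mean zero on $\X_R$, any $d\mid C$ and any $a_1$,
\begin{equation}\label{eq:prog}
\frac1C\sum_{\substack{a\bmod C\\a\equiv a_1\,(d)}}\Theta(m_a)\ll R^{O(1)}c^{-\delta}\|\Theta\| .
\end{equation}
Let $N_1$ be a small power of $c$. If $d>N_1$ the claim is trivial. Otherwise put $\Theta^*(h)=|N_1^{-1}\sum_{j\le N_1}\Theta(hn(dj))|$. Since $m_an(x)=n((a+x)/c)g_T$, the left side of \eqref{eq:prog} is bounded by $C^{-1}\sum_a\Theta^*(m_a)$. We have $\Theta^*(hn(x))-\Theta^*(h)\ll|x|\,\|\Theta\|$. So for $0<\tau<1$ this average is
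\[
\ll\tau\|\Theta\|+\frac1\tau\int_0^q\Theta^*(n(x)g_T)\,dx\ll\|\Theta\|\Big(\tau+\frac{N_1^{-\delta}+N_1^4R^{O(1)}c^{-\delta}}\tau\Big).
\]
Here we used \eqref{eq:horo}, and then \eqref{eq:mix} to bound $\int\Theta^*\le\|\Theta^*\|_2$. Taking for $\tau$ a small negative power of $N_1$ proves \eqref{eq:prog}.

In \eqref{eq:AH} we may assume $\int H=0$, by \eqref{eq:AB}. Up to $O(Ne^{-L}\|H\|)$, the left side is at most the square root of
\[
\frac1C\sum_{a\bmod C}\Big|\frac1N\sum_{j\le N}\varpi(a+j)H(m_{a+j})\Big|^2=\frac1{N^2}\sum_{j,j'\le N}\frac1C\sum_a\varpi(a)\varpi(a+j-j')\Theta_{j-j'}(m_a),
\]
where $\Theta_k(h)=H(hn(k))\overline{H(h)}$. By M\"obius inversion, $\varpi(a)\varpi(a+k)$ is a combination of indicators of classes modulo divisors of $C$, with total weight $c^{o(1)}$. So \eqref{eq:prog} lets us replace $\Theta_k$ by its integral, at a cost $O(R^{O(1)}N^2c^{-\delta}\|H\|^2)$. That integral is $O((1+|k|)^{-\delta}\|H\|^2)$ by \eqref{eq:mix}. This gives \eqref{eq:AH}.

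For \eqref{eq:HB} apply \eqref{eq:flip} with $d=-R\,(Ra)^*$. The bottom row of $\gamma$ is $(c,0)$ modulo $R$, so $\Gamma_R\gamma$ is a fixed coset $\Gamma_R\gamma_0$. Hence $H(m_a)=H'(m_{(Ra)^*})$, where $H'(h)=H(\gamma_0h^{(R)}S)$. The function $H'$ is $\Gamma_R$-invariant, has the same integral as $H$, and satisfies $\|H'\|\ll R\|H\|$. Now use \eqref{eq:AH} for the class $-\bar a_0$.
\end{proof}

\subsection{Joint independence}
\begin{thm}\label{thm:triple}
There is a $\delta>0$ with the following property. Let $(\log T)^3\le L\le T$, let $A,B$ be $L$-smooth, and let $H$ be a function on $\X$ with $|H|\le1$ and $\|H\|\le e^{\delta L}$. Then
\[
\E_\Omega\,A(a)H(m_a)B(a^*)=\langle A\rangle\langle B\rangle\int_\X H+O\big(e^{-\delta L/\log T}\big).
\]
\end{thm}

In the proof we remove $A$ by Cauchy--Schwarz, which produces two midpoints. A large correlation persists under dilation by a prime $p$. It then singles out a few of the $(p+1)^2$ pairs of Hecke neighbours of these midpoints. Summing over all positions of one midpoint costs only $p+1$, and what remains is governed by pairwise independence. Using many primes at once makes this gain outweigh all other losses.

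\begin{proof}
By \eqref{eq:AB} we may assume $\int H=0$. Call the left side $\kappa$. Let $\eta>0$ be a small constant, assume $\|H\|\le e^{\eta L}$, and put $P=e^{\eta L/\log T}$. Note that $P$ exceeds any fixed power of $T$. We suppose that $|\kappa|\ge P^{-1/100}$ and derive a contradiction for large $c$. Constants in exponents $O(\eta L)$ do not depend on $\eta$.

Let $R_0$ be a product of $s=\lceil14\log P\rceil$ distinct admissible primes in $[256,T^2]$. Let $\mathcal P$ be the set of admissible primes in $(P,2P]$. As $c$ has $O(T)$ prime factors, $R_0$ exists and $|\mathcal P|\gg P/\log P$. We have $R_0\le e^{O(\eta L)}$ and $(3/4)^s\le P^{-4}$. Vectors below are indexed by the divisors $r$ of $R_0$. Their inner product is $\langle\mathbf v,\mathbf b\rangle=\E_rv_r\overline{b_r}$, where $\E_r$ is the average over these divisors.

\smallskip
\emph{Step 1: two midpoints.} Let $N=\lfloor e^{L/2}\rfloor$, and define a measure on $\Omega\times\Omega$ by
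\[
\E'\,\Psi(a,a')=\frac1{CN^2}\sum_{b\bmod C}\ \sum_{j,j'\le N}\varpi(b+j)\varpi(b+j')\Psi(b+j,b+j').
\]
We have $\E'\,\Psi_1(a)\Psi_2(a')=\E_\Omega\Psi_1\tilde\Psi_2$, where $\tilde\Psi_2(a)=N^{-2}\sum_{j,j'}(\varpi\Psi_2)(a-j+j')$. If $|\Psi_2|\le1$, then $\tilde\Psi_2$ is $O(\log T)$ times an $L/2$-smooth function, and $\langle\tilde\Psi_2\rangle=\E_\Omega\Psi_2$. So Proposition \ref{prop:pair} gives a $\delta_0\in(0,1/10)$, independent of $\eta$, such that
\begin{align}
\E'\,H_1(m_a)H_2(m_{a'})&=\textstyle\int H_1\int H_2+O(e^{-\delta_0L}),\label{eq:HH}\\
\E'\,B_1((Ra)^*)H_2(m_{a'})B_2((Ra')^*)&=\langle B_1\rangle\langle B_2\rangle\textstyle\int H_2+O(e^{-\delta_0L}).\label{eq:BHB}
\end{align}
These hold for admissible $R\le e^{\delta_0L}$, functions $H_i$ on $\X_R$ with $\|H_i\|\le e^{\delta_0L}$, and $L/2$-smooth $B_i$. In particular the total mass is $1+O(e^{-\delta_0L})$, and we rescale it to 1.

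Let $p\in\mathcal P$ and $r\mid R_0$, and put $\Xi(a)=H(m_{pra})B((pra)^*)$. Then $\kappa=\E_\Omega A(pra)\Xi(a)$. The factor $A(pra)$ changes by $O(e^{-L/3})$ when $a$ is shifted by at most $N$. Averaging over these shifts and applying Cauchy--Schwarz gives $\E'\,\Xi(a)\overline{\Xi(a')}\gg|\kappa|^2$. Define
\[
\mathbf v_p(h,h')=\Big(H(h^{(pr)})\overline{H(h'^{(pr)})}\Big)_r,\qquad
\mathbf b_p(a,a')=\Big(\overline{B((pra)^*)}B((pra')^*)\Big)_r .
\]
The first is $\Gamma_{pR_0}$-invariant in each variable. Averaging over $r$ we find
\begin{equation}\label{eq:bias}
\E'\,|\langle\mathbf v_p(m_a,m_{a'}),\mathbf b_p(a,a')\rangle|\gg|\kappa|^2 .
\end{equation}

\emph{Step 2: Hecke neighbours give almost orthogonal vectors.} Let $U_p$ be a set of representatives for the $p+1$ cosets in $\Gamma_{pR_0}\backslash\Gamma_{R_0}$. Put
\[
\beta_p(h,h')=\sum_{(u_1,u_1')\ne(u_2,u_2')}\big|\langle\mathbf v_p(u_1h,u_1'h'),\mathbf v_p(u_2h,u_2'h')\rangle\big|^8,
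\]
where both pairs run through $U_p^2$. This is a function on $\X_{R_0}\times\X_{R_0}$. We claim that
\begin{equation}\label{eq:beta}
\E'\,\beta_p(m_a,m_{a'})\ll1 .
\end{equation}
Expand the eighth powers, and write the sum as the full sum minus the diagonal. This exhibits $\beta_p$ as a difference of two averages of products $\Theta(h)\overline{\Theta(h')}$, with $\Theta$ on $\X_{R_0}$ and $\|\Theta\|\le e^{O(\eta L)}$. By \eqref{eq:HH} it suffices to show that $\iint\beta_p\ll1$.

Fix one term, with $u_1\ne u_2$, say. The inner product in it is $Z=\E_r\,\theta_r(h^{(r)})\overline{\theta'_r(h'^{(r)})}$, where
\[
\theta_r(h)=H\big((u_1^{(r)}h)^{(p)}\big)\overline{H\big((u_2^{(r)}h)^{(p)}\big)}
\]
and $\theta_r'$ is formed in the same way from $u_1',u_2'$. Since $u^{(r)}\in\Gamma$ for $u\in\Gamma_{R_0}$, these functions are $\Gamma(pq)$-invariant. We regard $Z$ as a random variable, with $h,h'$ independent and uniform on a finite cover of $\X_{R_0}$.

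The lower left entry of $(u_1u_2^{-1})^{(r)}$ is prime to $p$. So $(u_1u_2^{-1})^{(pr)}$ is proportional to a primitive matrix of determinant $p^2$. Since $\int H=0$, \eqref{eq:hecke} gives $|\int\theta_r|\le3p^{-1/2}$, and hence $|\E Z|\le3p^{-1/2}$.

Now let $r_1,r_2\mid R_0$, and suppose that $j$ primes divide exactly one of them. Right translations preserve means and $L^2$-norms, and all prime factors of $R_0$ are at least $256$. So \eqref{eq:hecke} in level $pq$ bounds the covariance of $\theta_{r_1}(h^{(r_1)})$ and $\theta_{r_2}(h^{(r_2)})$ by $2^{-j}$, and likewise for $\theta'$. The mean of $2^{-j}$ over $r_1,r_2$ is $(3/4)^s$. Thus $Z$ has variance at most $2P^{-4}$. As $|Z|\le1$, we get $\E|Z|^8\ll P^{-4}$. There are $O(P^4)$ terms, and \eqref{eq:beta} follows.

For a vector $\mathbf b$ with entries of modulus at most 1, put
\[
Y_p(h,h';\mathbf b)=\frac{|\langle\mathbf v_p(h,h'),\mathbf b\rangle|^8}{1+\beta_p(h,h')}\in[0,1].
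\]
This has Lipschitz constant $e^{O(\eta L)}$ in $h$ and $h'$. Consider the Gram matrix of the vectors $\mathbf v_p(uh,u'h')^{\otimes4}$, for $u,u'\in U_p$. Its diagonal entries are at most 1, and its off-diagonal part has Hilbert--Schmidt norm $\beta_p^{1/2}$. Its norm is therefore at most $1+\beta_p^{1/2}$. Testing these vectors against $\mathbf b^{\otimes4}$ gives, for all $h,h',\mathbf b$,
\begin{equation}\label{eq:bessel}
\sum_{u,u'\in U_p}Y_p(uh,u'h';\mathbf b)\le2 .
\end{equation}

\emph{Step 3: a lower bound.} Write $Y_p$ for $Y_p(m_a,m_{a'};\mathbf b_p(a,a'))$. By \eqref{eq:bias}, \eqref{eq:beta} and H\"older's inequality, $\E'Y_p\gg|\kappa|^{16}\ge P^{-1/6}$. Let
\[
k=\Big\lfloor\frac{\delta_0L}{4\log P}\Big\rfloor\ll\log T,\qquad\text{so that}\quad e^{\delta_0L/5}\le P^k\le e^{\delta_0L/4}.
\]
Let $\bar Y$ be the mean of the $Y_p$ over $\mathcal P$. The mean of $Y_{p_1}\cdots Y_{p_k}$ over tuples of distinct primes is at least $\max(0,\bar Y-k/|\mathcal P|)^k$. By Jensen's inequality there are distinct $p_1,\dots,p_k\in\mathcal P$ with
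\begin{equation}\label{eq:lower}
\E'\,Y_{p_1}\cdots Y_{p_k}\ge P^{-k/5}.
\end{equation}
Put $R=R_0p_1\cdots p_k$. For small $\eta$ we have $R\le e^{\delta_0L}$.

\smallskip
\emph{Step 4: an upper bound.} Every $m_a$ has height at most $c$. Up to that height, the standard fundamental domain of $\SL(\Z)$ in $G$ is covered by $O(\epsilon^{-3}T)$ balls of radius $\epsilon$. We choose $\epsilon=e^{-O(\eta L)}$ so small that moving $h$ by $\epsilon$ changes each $Y_p(h,h';\mathbf b)$ by at most $P^{-2}$. We obtain a set $\mathcal N\subset G$ such that every $m_a$ lies within $\epsilon$ of $\Gamma_{R_0}\mathcal N$, and for small $\eta$
\[
|\mathcal N|\le e^{O(\eta L)}\le P^{k/2}.
\]
Let $U=\Gamma_R\backslash\Gamma_{R_0}$, which the Chinese remainder theorem identifies with $\prod_iU_{p_i}$. By positivity,
\begin{equation}\label{eq:net}
\E'\,Y_{p_1}\cdots Y_{p_k}\le\sum_{h\in\mathcal N}\sum_{u\in U}\E'\prod_{i=1}^k\Big(Y_{p_i}\big(uh,m_{a'};\mathbf b_{p_i}(a,a')\big)+P^{-2}\Big).
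\end{equation}

Fix $h$ and $u$, and expand the product and the eighth powers. Since $(p_ira)^*=\frac R{p_ir}(Ra)^*$, we obtain a combination, of total weight at most $2^k$, of functions
\[
B_1((Ra)^*)\,H_2(m_{a'})\,B_2((Ra')^*).
\]
Here $H_2$ is a function on $\X_R$ with $\|H_2\|\le e^{O(\eta L)}$. Each of $B_1,B_2$ is a product of at most $8k$ dilates of $B$ or $\overline B$ by divisors of $R$, so it is $L/2$-smooth. Thus \eqref{eq:BHB} applies. At a cost $O(2^ke^{-\delta_0L})$, we may replace $(Ra)^*$, $(Ra')^*$ and $m_{a'}$ by two uniform residues and a uniform point of $\X_R$, all three independent.

The vectors $\mathbf b_{p_i}$ are now determined by the two residues, which we fix. Write the point of $\X_R$ as $u'h'$, with $u'$ uniform in $U$ and $h'$ in a fundamental domain of $\Gamma_{R_0}$. The sum over $u$ and the mean over $u'$ factor over the primes. By \eqref{eq:bessel} they give
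\[
\prod_{i=1}^k\frac1{p_i+1}\sum_{u,u'\in U_{p_i}}\Big(Y_{p_i}(uh,u'h';\mathbf b_{p_i})+P^{-2}\Big)\le\Big(\frac{11}P\Big)^k .
\]
Finally $|U|\le(3P)^k$ and $e^{-\delta_0L}\le P^{-4k}$. So \eqref{eq:lower} and \eqref{eq:net} yield
\[
P^{-k/5}\ll P^{k/2}\big((11/P)^k+(6P)^kP^{-4k}\big),
\]
which is false for large $P$. Hence $|\kappa|<P^{-1/100}$.
\end{proof}

\section{Moments with a fixed denominator}\label{sec:moments}

Let $\ell=l(v)+l(w)$, and let $\alpha_1,\dots,\alpha_\ell$ be the letters of $v$ followed by the barred letters of $w$. Integrating along the vertical line we have
\begin{equation}\label{eq:simplex}
I_{i\infty}^{a/c}(v)\overline{I_{i\infty}^{a/c}(w)}=\int_{\mathcal D}\prod_{j=1}^\ell\xi_{\alpha_j}(t_j)\,d\bt,
\end{equation}
where $\mathcal D\subset\R^\ell$ is given by $t_1>\dots>t_{l(v)}$ and $t_{l(v)+1}>\dots>t_\ell$. By \eqref{eq:xi} and cuspidality, $\xi_\alpha(t)$ decays exponentially in the distance from $t$ to $[0,2T]$.

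We use joint cumulants, in the spirit of \cite{BjGo}. A moment is the sum, over the partitions of its index set, of the products of the cumulants of the blocks. A cumulant is a polynomial in the moments. For bounded variables it is $O(\epsilon)$ if they split into two nonempty groups across which all moments factor up to $O(\epsilon)$.

Fix a nonempty set of indices and renumber it $1,\dots,k$. For $\bt\in\R^k$ put $|\bt|=\max|t_j|$. Let $\kappa_c(\bt)$, $\kappa^0(\bt)$, $\kappa^-(\bt)$ and $\kappa^+(\bt)$ be the joint cumulants of the four families
\[
\xi_{\alpha_j}(t_j),\qquad\phi_{\alpha_j}(hg_{t_j}),\qquad\phi_{\alpha_j}(n(x)g_{t_j}),\qquad-\phi'_{\alpha_j}(n(x)g_{-t_j}),
\]
where $a\in\Omega$, $h\in\X$ and $x\in[0,q]$ are uniform. The function $\kappa^0$ is invariant under simultaneous translation of the $t_j$.

\begin{lem}\label{lem:cum}
We have $\kappa^0(\bt)\ll e^{-\delta\max|t_i-t_j|}$. Moreover
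\[
\kappa^-(\bt)=1_{t_1\ge0}\,\kappa^0(\bt)+\rho^-(\bt),\qquad\kappa^+(\bt)=1_{t_1\le0}\,\kappa^0(\bt)+\rho^+(\bt),
\]
with $\rho^\pm(\bt)\ll e^{-\delta|\bt|}$.
\end{lem}

\begin{proof}
Let $\tau=\max t_j$, suppose $0<\Lambda\le\tau$, and fix a small $\eta>0$. There is an $L=\eta^i\Lambda$ with $1\le i\le k$ such that no $t_j$ lies in $(\tau-L,\tau-\eta L)$. Apply \eqref{eq:horo} with $s=\tau-L$ and $t=\tau$, placing the factors below this gap in $A$ and those above it in $H$. Then $\|H\|\ll e^{\eta L}$. If no $t_j$ lies below the gap, we get $\kappa^-=\kappa^0+O(e^{-\delta\Lambda})$. Otherwise we get $\kappa^-\ll e^{-\delta\Lambda}$.

Translate $\bt$ to $+\infty$, so that $\kappa^-\to\kappa^0$, and take $\Lambda=\max|t_i-t_j|$. This proves the first claim. With that known, the choice $\Lambda=\tau$ gives $\kappa^--\kappa^0\ll e^{-\delta\tau}$. This bounds $\rho^-$ when $|\bt|=\tau$, because $\kappa^0$ is small if also $t_1<0$. If instead $|\bt|=-\min t_j$, then $\kappa^-$ is small by cuspidality and $1_{t_1\ge0}\kappa^0$ is small by the first claim. The proof for $\kappa^+$ is the same, since $-\phi'_\alpha(hg_{-t})=\phi_\alpha(\gamma hSg_t)$.
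\end{proof}

\begin{prop}\label{prop:cum}
Uniformly for $\bt\in\R^k$,
\[
\kappa_c(\bt)=1_{[0,2T]}(t_1)\,\kappa^0(\bt)+\rho^-(\bt)+\rho^+(\bt-2T)+O(e^{-\delta T/\log T}).
\]
\end{prop}

\begin{proof}
Fix a small $\eta>0$. Choose $L=\eta^iT$ with $1\le i\le k+1$ such that no $t_j$ satisfies $\eta L<|t_j-T|<L$. The times then fall into an early, a middle and a late group. Consider the three expressions in \eqref{eq:xi}. Up to bounded factors, a product of early variables is an $L$-smooth function of $a$, and a product of late variables is an $L$-smooth function of $a^*$. Their means differ by $O(e^{-L})$ from the corresponding means over $x$. A product of middle variables has the form $H(m_a)$ with $\|H\|\ll e^{\eta L}$. So Theorem \ref{thm:triple} applies to all the moments.

If two or more groups are nonempty, then $\kappa_c(\bt)$ is within the error term. By Lemma \ref{lem:cum}, so are the three main terms. If only one group is nonempty, then up to the error $\kappa_c(\bt)$ equals $\kappa^-(\bt)$, $\kappa^0(\bt)$ or $\kappa^+(\bt-2T)$, respectively. In each case the claim follows from Lemma \ref{lem:cum}.
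\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Average \eqref{eq:simplex} over $\Omega$ and restrict the integral to $[-T,3T]^\ell$. Expand the moment in cumulants, insert Proposition \ref{prop:cum}, and remove the restriction again in the main terms. The total error is $O(e^{-\delta T/\log T})$.

In each main term, some number $b$ of blocks carry $\kappa^0$ and the others carry $\rho^\pm$. By \eqref{eq:hol} the term vanishes unless each of these $b$ blocks contains letters of both $v$ and $w$. So we may assume $b\le\min(l(v),l(w))$.

Let $s_1,\dots,s_b\in[0,2T]$ be the first variables of these blocks. As the remaining coordinates $\mathbf o$, take $t_j-s_i$ in the $i$th of these blocks, $t_j$ in a block carrying $\rho^-$, and $t_j-2T$ in a block carrying $\rho^+$. The term becomes
\[
\int K(\mathbf o)\,V_{\mathbf o}(T)\,d\mathbf o,\qquad V_{\mathbf o}(T)=\operatorname{vol}\{\mathbf s\in[0,2T]^b:\bt\in\mathcal D\},
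\]
where $K(\mathbf o)\ll e^{-\delta|\mathbf o|}$ does not depend on $T$.

Suppose $T>(\ell+1)|\mathbf o|$, and fix the order of the $s_i$. They divide $[0,2T]$ into $b+1$ gaps. Call a gap long if it exceeds $2|\mathbf o|$; at least one gap is long. The condition $\bt\in\mathcal D$ depends only on which gaps are long and on the lengths of the others. If $j$ gaps are long and the others have total length $\lambda$, integration over the long gaps gives $(2T-2j|\mathbf o|-\lambda)^{j-1}/(j-1)!$. So in this range $V_{\mathbf o}(T)$ is a polynomial in $T$ of degree at most $b$, with coefficients $O((1+|\mathbf o|)^\ell)$. Integrating against $K$ gives a polynomial of degree at most $b$, up to $O(e^{-\delta T})$.

The resulting polynomial depends on $c$ and $a_0$ only through the forms $f_i'$. These are determined by the coset $\Gamma_0(q)\gamma$, that is, by $ca_0\bmod q$. Its average over $a_0$ therefore depends only on $\gcd(c,q)$.

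For the coefficient of degree $l$ we apply Theorem \ref{thm:law}, whose proof does not use this section, to $\Phi(z_1,z_2)=z_1\overline{z_2}$. It\^o's isometry gives $\E\,W_1(v)\overline{W_1(w)}=\sigma_{i_1j_1}\cdots\sigma_{i_lj_l}/l!$, which completes the proof.
\end{proof}

\section{Distribution with a fixed denominator}\label{sec:law}

\begin{prop}\label{prop:product}
If $\psi$ and $\psi'$ have order $0$, then
\[
\E_\Omega\,\psi(F_T(a/c))\,\psi'(F_T'(a^*/c))=\E\,\psi(W_T)\;\E\,\psi'(W_T)+O(1/T).
\]
\end{prop}

\begin{proof}
Write $F_t=F_t(a/c)$ and $F_t'=F_t'(a^*/c)$, and put
\[
E(t)=\E_\Omega\,\psi(F_t)\psi'(F_t'),\qquad E_0(t)=\E\,\psi(W_t)\;\E\,\psi'(W_t).
\]
Let $T_j=T-(\log T)^{3+j}$ for $j=0,1,2$. If $u$ has order 0, then by \eqref{eq:trivial} $u(F_{T_j})$ is $T^{O(1)}$ times a $(T-T_j)$-smooth function of $a$. The same holds for $u'(F'_{T_j})$ as a function of $a^*$. Theorem \ref{thm:triple} therefore gives
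\begin{equation}\label{eq:frozen}
\E_\Omega\,u(F_{T_j})H(m_a)u'(F'_{T_j})=\mu_{T_j}(u)\,\mu'_{T_j}(u')\int_\X H+O(T^{-10})
\end{equation}
for bounded $H$ with $\log\|H\|\ll(\log T)^{2+j}$. Here $\mu'$ is defined from $F'$. Taking $H=1$ and using Proposition \ref{prop:half}, we get $E(T_0)=E_0(T_0)+O(1/T)$. It now suffices to show that
\begin{equation}\label{eq:deriv}
\partial_tE(t)=\partial_tE_0(t)+O\big(e^{t-T}T^{-1}+T^{-4/3}\big)\qquad(T_0\le t\le T).
\end{equation}

By \eqref{eq:ode} and \eqref{eq:xi},
\[
\partial_tE(t)=\sum_\alpha\E_\Omega\,\xi_\alpha(t)D_\alpha\psi(F_t)\psi'(F_t')-\sum_\alpha\E_\Omega\,\xi_\alpha(2T-t)\psi(F_t)D_\alpha\psi'(F_t').
\]
In the first sum, write $D_\alpha\psi(F_t)\psi'(F'_t)$ as its value at $T_1$ plus the integral of its derivative. The value at $T_1$ contributes $O(T^{-10})$ by \eqref{eq:frozen}, since $\int\phi_\alpha=0$. What remains is
\[
\sum_{\alpha,\beta}\int_{T_1}^t\E_\Omega\Big(\xi_\alpha(t)\xi_\beta(s)\,D_\beta D_\alpha\psi(F_s)\psi'(F_s')-\xi_\alpha(t)\xi_\beta(2T-s)\,D_\alpha\psi(F_s)D_\beta\psi'(F_s')\Big)ds .
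\]
We replace $F_s,F_s'$ by $F_{T_2},F'_{T_2}$. By \eqref{eq:ode} the error involves three operators $D$, so it is $O(T^{-3/2}(\log T)^{O(1)})$ by Lemma \ref{lem:Lp}. Now \eqref{eq:frozen} applies with $j=2$. The integrals over $\X$ are given by \eqref{eq:hol} and \eqref{eq:corr}.

The second term in the integrand is then $O(e^{t+s-2T}/T+T^{-10})$, and its integral is acceptable in \eqref{eq:deriv}. In the first term only the pairs $(\alpha,\beta)=(i,\bar j)$ and $(\bar j,i)$ survive. As $\int_0^\infty\cosh^{-2}(s/2)\,ds=2$, each of them receives the weight $\sigma_{ij}/2+O(T^{-10})$. Up to the error in \eqref{eq:deriv}, the first sum therefore equals
\[
\mu_{T_2}(\LL\psi)\,\mu'_{T_2}(\psi')=\E\,\LL\psi(W_t)\;\E\,\psi'(W_t)+O\big(T^{-2}(\log T)^5\big).
\]
Here we used Proposition \ref{prop:half} and $\partial_s\E\,u(W_s)=\E\,\LL u(W_s)$. In the same way the second sum, with its sign, gives $\E\,\psi(W_t)\,\E\,\LL\psi'(W_t)$. The two add up to $\partial_tE_0(t)$, which proves \eqref{eq:deriv}.
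\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Regard $\Phi$ as a function on $\mathcal G$, and put
\[
\Psi(J,J')=\Phi\big([2^{-1/2}](J'^{-1}J)\big).
\]
The group operations are polynomial, so the derivatives of $\Psi$ grow at most polynomially. By \eqref{eq:split} and \eqref{eq:glue} we must show that
\[
\E_\Omega\,\Psi\big([T^{-1/2}]F_T,[T^{-1/2}]F_T'\big)=\E\,\Psi(W_1,W_1')+O(1/T).
\]
For a large integer $K$, the function $|J|^{-2K}|J'|^{-2K}\Psi$ has integrable derivatives up to any prescribed order. By Fourier inversion, $\Psi$ is then an integral of products $\psi_\zeta(J)\psi_{\zeta'}(J')$ against an integrable weight, where
\[
\psi_\zeta(J)=(1+|\zeta|)^{-10}|J|^{2K}e^{i\Re\langle\zeta,J\rangle}.
\]
These functions and their first ten derivatives are $O(|J|^{2K})$ uniformly in $\zeta$. So Proposition \ref{prop:product} applies uniformly and gives the estimate. Convergence in distribution follows by taking $\Phi$ of compact support.
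\end{proof}

\end{document}
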